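\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gap}{{-}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\SP}{sp}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lin}{Lin}

\title{Periodic Indexing: Optimal Hardness for\\ Multiple Alignment, Median, and Center Strings}
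\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three standard ways to summarize a collection of strings under edit distance. A \emph{median} minimizes the average distance to the strings, a \emph{center} minimizes the largest distance, and a \emph{sum-of-pairs multiple alignment} minimizes the total cost of all induced pairwise alignments. Each can be approximated within a factor of $2$ from the triangle inequality alone. Whether any smaller constant is achievable in polynomial time is a long-standing question.

We show that $2$ is optimal for all three problems. For every $\eps>0$, a polynomial-time $(2-\eps)$-approximation for any one of them would imply $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. This holds for binary strings and for every fixed metric scoring matrix, including Levenshtein distance and insertion-deletion distance. To our knowledge, even an approximation scheme had not been excluded for these two distances.

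The proof attaches an index to each symbol, as Haeupler, Shahrasbi, and Sudan do to reduce list decoding of insertions and deletions to list recovery. We make the index periodic. An alignment is then free to pick one candidate from a list by shifting, at almost no cost, and it can do little else. Nesting such choices lets an alignment act as the prover in a sum-check protocol.
\end{abstract}

\section{Introduction}

We ask how well one can approximate a ``consensus'' of many strings that differ by insertions, deletions, and substitutions. Such a consensus is the goal of multiple sequence alignment in computational biology, and it is the basic step in clustering strings. The simplest algorithm uses one of the input strings as the consensus, and it loses a factor of at most two. Three decades of work have improved this only by terms that vanish as the number of strings grows. This paper shows that, under a standard complexity assumption, no smaller constant is possible. We begin with the definitions and the history of the question.

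\subsection{Consensus Under Edit Distance}

Fix a finite alphabet $\Sigma$ with at least two letters, a gap symbol $\gap\notin\Sigma$, and a metric $\mu$ on $\Sigma\cup\{\gap\}$, scaled so that its smallest positive value is $1$. An \emph{alignment} of strings $s_1,\dots,s_m$ is a matrix whose $i$th row spells $s_i$ once its gaps are removed. The \emph{cost} of two rows is the sum, over all columns, of the $\mu$-distance between their entries. The \emph{edit distance} $\ED(s,s')$ is the least cost of an alignment of $s$ and $s'$. Levenshtein distance is the case in which all positive values of $\mu$ equal $1$. Insertion-deletion distance is the case in which a letter is at distance $1$ from the gap and at distance $2$ from other letters.

For a list $\mathcal S=(s_1,\dots,s_m)$, the center, median, and sum-of-pairs alignment problems ask for
\[
\rad(\mathcal S)=\min_z\max_i \ED(z,s_i),\qquad
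\med(\mathcal S)=\min_z\frac1m\sum_i \ED(z,s_i),
\]
\[
\SP(\mathcal S)=\min_{\text{alignments}}\ \frac1{m^2}\sum_{i,j}\mathrm{cost}(\text{row }i,\text{row }j),
\]
where $z$ ranges over all of $\Sigma^*$. The median problem is also known as star alignment or the Steiner string problem. The three quantities satisfy
\begin{equation}\label{eq:chain}
\tfrac12\SP(\mathcal S)\le\med(\mathcal S)\le\rad(\mathcal S),
\end{equation}
and each has a polynomial-time $2$-approximation. Appendix~\ref{app:two} recalls the short proofs.

\paragraph{Previous Work.}
Gusfield~\cite{Gus} obtained the ratio $2-2/m$ for sum-of-pairs alignment and for the median. For sum-of-pairs alignment, Pevzner~\cite{Pev} improved this to $2-3/m$, and Bafna, Lawler, and Pevzner~\cite{BLP} to $2-l/m$ for every fixed $l$. Doing better is one of the open problems collected by Jiang, Kearney, and Li~\cite{JKL}. For the median, the question was taken up by Chakraborty, Das, and Krauthgamer~\cite{CDK}, who achieved a constant below $2$ when all strings are permutations. Approximation schemes exist for the center under Hamming distance~\cite{LMW02} and for alignments confined to a band of constant width~\cite{LMW00}.

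Exact optimization is known to be hard. For sum-of-pairs alignment this was shown in increasing generality in~\cite{WJ,BDV,Just}, and finally for every metric by Elias~\cite{Eli}. For the median and the center it was shown by de la Higuera and Casacuberta~\cite{HC} and, over the binary alphabet, by Nicolas and Rivals~\cite{NR}. The inapproximability results that we know of concern variants, with scores that are not metrics~\cite{WJ,Just} or with weights on the pairs of strings~\cite{Man}.

\subsection{Our Results}

We first state the hardness result and then describe the embedding behind it.

\subsubsection{Hardness of Consensus}

One reduction serves all three problems. Its completeness is stated for the largest quantity in~\eqref{eq:chain} and its soundness for the smallest.

\begin{theorem}\label{thm:main}
Fix $\Sigma$, $\mu$, and $\eps>0$. There is a deterministic algorithm that maps a 3SAT formula of size $n$, in time $n^{O(\log\log n)}$, to a number $\Delta>0$ and a list $\mathcal S$ of strings over two letters of $\Sigma$ such that:
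\begin{itemize}
\item if the formula is satisfiable, then $\rad(\mathcal S)\le(1+\eps)\Delta$;
\item if it is not, then $\SP(\mathcal S)\ge(4-\eps)\Delta$.
\end{itemize}
\end{theorem}

By~\eqref{eq:chain}, each of $\frac12\SP$, $\med$, and $\rad$ is at most $(1+\eps)\Delta$ in the first case and at least $(2-\eps/2)\Delta$ in the second. This gives the following.

\begin{corollary}\label{cor:main}
Fix $\Sigma$, $\mu$, and $\eps>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, none of sum-of-pairs alignment, median string, and center string can be approximated within a factor of $2-\eps$ in polynomial time.
\end{corollary}

The reduction is slightly superpolynomial, so we do not prove NP-hardness. The assumption in Corollary~\ref{cor:main} follows, for instance, from the Exponential Time Hypothesis.

\subsubsection{Embedding Linear Equations via Periodic Indexing}

The main step, Theorem~\ref{thm:embed}, turns vectors and linear equations into strings. For a certain unit $r$, the string of a vector is within distance about $r$ of the string of \emph{every} equation that it satisfies. The strings of two equations with the same left side and different right sides are at distance about $4r$. The same holds for a constant number of equations taken together. In a satisfiable instance, the string of a solution therefore has radius about $r$. In an unsatisfiable one, any multiple alignment has to line up contradictory equations, and we show that the average pair of rows then pays about $4r$.

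Our use of indices follows Haeupler, Shahrasbi, and Sudan~\cite{HSS}, who build on the synchronization strings of~\cite{HS}. They attach an index to each symbol, so that matching the indices converts insertions and deletions into a list of candidates for each position. An outer code designed for Hamming-type errors then copes with the lists. Our construction has two loosely analogous layers, with a different index. Theirs is chosen to have no large matching with itself. Ours is periodic, so it has large self-matchings, and these consist essentially of shifts by whole periods. We fill the periods with the orbit of a finite group, and a shift then selects one candidate from that orbit (Theorem~\ref{thm:blackbox}). The outer code is a Reed--Solomon code, in which two contradictory claims stay contradictory in most positions whichever candidates are selected. Since rate is of no concern here, our indices can simply be explicit labels.

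\paragraph{Other Ideas Used.}
The outer code is the sum-check protocol~\cite{LFKN} for inner products~\cite{AW}, in the folding form of Bootle et al.~\cite{BCCGP}. Chen, Goldwasser, Lyu, Rothblum, and Rubinstein~\cite{CGLRR} already simulated interactive proofs by common subsequences, for fine-grained hardness. The additional difficulty here is that a prover's move must cost almost nothing in edit distance. Cheap cyclic shifts and quotients of the Hamming cube appear in the nonembeddability results of Khot and Naor~\cite{KN}, and nested shifts in the query lower bound of Andoni, Krauthgamer, and Onak~\cite{AKO}. The symmetry of the coloring game was exploited by Feige, Halld\'orsson, Kortsarz, and Srinivasan~\cite{FHKS}. A pattern of distances $1$ versus $4$ is used for clustering in $\ell_\infty$ by Cohen-Addad, Karthik, and Lee~\cite{CKL}. Finally, Bhangale, Chakraborty, and Kumar~\cite{BCK} applied synchronization strings to the hardness of longest common subsequence.

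\section{Definitions and Preliminaries}\label{sec:prelim}

Hidden constants may depend on $\mu$ and $\eps$, and on the parameter $k$ introduced later. Logarithms are binary. A product of strings denotes concatenation, and $\LCS$ is the length of a longest common subsequence.

\subsection{Indexed Strings}

An \emph{indexed symbol} is a pair $(a,\beta)$ of an index $a$ and a bit $\beta$. An \emph{indexed string} is a sequence of indexed symbols. We write $t\circ U$ for the string obtained from $U$ by replacing each index $a$ with the pair $(t,a)$.

We use one measure for lower bounds and another for upper bounds.

\begin{definition}[Two distances]
For indexed strings $U,U'$ of equal length, let $D(U,U')=|U|-\LCS(U,U')$.

For $W\ge1$, let $D_W(U,U')$ be the least cost of a monotone partial matching between $U$ and $U'$ that only matches symbols with equal indices. A matched pair with different bits costs $1$, and each unmatched symbol of either string costs $W$.
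\end{definition}

Both measures are unchanged when $t\circ$ is applied to both strings, and $D_W$ is subadditive under concatenation. The next lemma relates them to edit distance. We reserve one indexed symbol $\#$, with an index of its own, as a marker. The string $U^\circ$ is $U$ with its markers removed.

\begin{lemma}[Binary encoding]\label{lem:binary}
For a set of at most $2^\ell$ indices, put $W=\lceil(2\ell+6)\max\mu\rceil$. There are codewords $C(a,\beta)$ over two letters of $\Sigma$, of length at most $2\ell+6$, such that the symbol-by-symbol encoding $\Enc$ has these properties for all indexed strings $U,U'$.
\begin{enumerate}
\item[(a)] Every occurrence of a codeword as a substring of $\Enc(U)$ is the encoding of one of the symbols of $U$, in its own position.
\item[(b)] $\ED(\Enc(U),\Enc(U'))\le D_W(U,U')$.
\item[(c)] In every alignment of $\Enc(U)$ and $\Enc(U')$, the two rows differ in at least $|U^\circ|-\LCS(U^\circ,U'^\circ)$ columns.
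\end{enumerate}
\end{lemma}

\begin{proof}
The smallest positive value of $\mu$ is attained either by a letter and the gap or by two letters. So we can name two letters $0$ and $1$ in such a way that $\mu(0,\gap)=1$ or $\mu(0,1)=1$. Write an index as bits $a_1\cdots a_\ell$ and put $\bar a=110\,a_10\,a_20\cdots a_\ell0$. Define
\[
C(a,\beta)=\bar a\,0^\beta\,10\quad\text{if }\mu(0,\gap)=1,
\qquad
C(a,\beta)=\bar a\,\beta\,0\quad\text{otherwise.}
\]
Each codeword begins with $11$, has no other pair of adjacent ones, and ends with $0$. An occurrence of a codeword in $\Enc(U)$ therefore begins where the encoding of some symbol begins. No codeword is a prefix of another, and (a) follows.

Part (b) holds because $\ED(C(a,0),C(a,1))\le1$, and aligning a whole codeword with gaps costs at most $W$.

For (c), the \emph{span} of a codeword in a row is the range of columns from its first letter to its last. Call a codeword of $\Enc(U)$ intact if the two rows agree throughout its span. Spans in one row are disjoint, so the number of codewords that are not intact is at most the number of differing columns. By (a), an intact codeword is aligned with an equal codeword of $\Enc(U')$. Hence the intact codewords other than markers form a common subsequence of $U^\circ$ and $U'^\circ$.
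\end{proof}

\subsection{The Coloring Game}

We reduce from a gap version of 3-coloring, due to Petrank~\cite{Pet}, in the following bounded-degree form.

\begin{theorem}[Feige et al.~\cite{FHKS}]\label{thm:coloring}
There are a constant $c_0>0$ and a polynomial-time map from 3SAT formulas to $5$-regular graphs with the following property. A satisfiable formula gives a $3$-colorable graph. An unsatisfiable formula gives a graph in which every $3$-coloring leaves at least a $c_0$ fraction of the edges monochromatic.
\end{theorem}

The \emph{$\tau$-fold coloring game} on a graph $(V,E)$ is played as follows. The verifier draws $\be=(e_1,\dots,e_\tau)$ uniformly from $E^\tau$, and independently draws a uniform endpoint $w_i$ of each $e_i$. The first prover sees $\be$ and, for each $i$, gives two different colors from $\{1,2,3\}$ to the endpoints of $e_i$. The second prover sees $\bw=(w_1,\dots,w_\tau)$ and gives a color to each $w_i$. They win if they agree on the color of $w_i$ for every $i$.

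For the graph of an unsatisfiable formula, the $1$-fold game has value at most $1-c_0/2$. Indeed, the second prover's strategy is a coloring, and the first prover contradicts it on an endpoint of each monochromatic edge. Raz's parallel repetition theorem therefore gives the following.

\begin{theorem}[Raz~\cite{Raz}]\label{thm:raz}
For every $\eps>0$ there is a constant $\tau$ such that the $\tau$-fold coloring game has value at most $\eps$ on the graph of every unsatisfiable formula.
\end{theorem}

\section{Selecting from a List by Shifting}\label{sec:shift}

This section gives a general way to build embeddings one step at a time. Throughout it, $\kappa\ge8$ and $W\ge1$ are fixed integers and
\[
\eta=\frac1{\kappa^2W}.
\]

A \emph{system} consists of a set of \emph{assignments}, a set of \emph{queries}, a relation ``$x$ satisfies $y$'' between assignments and queries, and a symmetric relation ``$y$ conflicts with $y'$'' between queries.

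\begin{definition}[Embedding]
An \emph{embedding} of a system with length $N$ and error $\sigma$ gives an indexed string $Z(x)$ to each assignment and an indexed string $S(y)$ to each query. All these strings have length $N$. With $r=N/\kappa$, we require
\begin{align*}
D_W(Z(x),S(y))&\le(1+\sigma)r&&\text{if $x$ satisfies $y$,}\\
D(S(y),S(y'))&\ge4(1-\sigma)r&&\text{if $y$ conflicts with $y'$.}
\end{align*}
\end{definition}

\begin{definition}[Step]
Let $G$ be a finite abelian group and $T$ a finite set with $|T|\ge2$. A \emph{$(G,T)$-step with loss $\lambda$} from a system $\mathcal P$ to a system $\mathcal P'$ maps each assignment $x$ and each query $y$ of $\mathcal P$ to arrays $(x_{g,t})$ and $(y_{g,t})$ of assignments and queries of $\mathcal P'$, where $g\in G$ and $t\in T$. We require the following.
\begin{enumerate}
\item[(i)] If $x$ satisfies $y$, there is $h\in G$ such that $x_{g,t}$ satisfies $y_{g+h,t}$ for all $g$ and $t$.
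\item[(ii)] If $y$ conflicts with $y'$, then for all $g,g'\in G$, the query $y_{g,t}$ conflicts with $y'_{g',t}$ for at least $(1-\lambda)|T|$ values of $t$.
\end{enumerate}
\end{definition}

One may think of $h$ as a prover's message and of $t$ as the verifier's random reply.

\begin{theorem}\label{thm:blackbox}
Let $0\le\sigma,\lambda\le1$. Suppose that there is a $(G,T)$-step with loss $\lambda$ from $\mathcal P$ to $\mathcal P'$, where $G$ is a product of $s$ cyclic groups. If $\mathcal P'$ has an embedding with length $N$ and error $\sigma$, then $\mathcal P$ has an embedding with length $N|T||G|\lceil s/\eta\rceil^s$ and error $\sigma+\lambda+8/\kappa$. Its index set is the product of $T$ with the previous index set.
\end{theorem}

Here the factor $\lceil s/\eta\rceil^s$ is read as $1$ when $s=0$.

The proof has two parts. First we list the elements of a group in an order that is almost preserved by every translation (Lemma~\ref{lem:word}). Then we show that a periodic index allows an alignment to use these translations and little else (Lemma~\ref{lem:periodic}). The first lemma is stated for solvable groups because Section~\ref{sec:hardness} needs a nonabelian one. For a word $\omega$ over a group, $\omega h$ denotes the word obtained by multiplying every letter by $h$ on the right.

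\begin{lemma}\label{lem:word}
Let $G$ be a finite group with a chain $\{1\}=G_0\trianglelefteq G_1\trianglelefteq\cdots\trianglelefteq G_s=G$ whose successive quotients are cyclic. There is a word $\omega$ over $G$ of length $R=|G|\lceil s/\eta\rceil^s$ such that
\[
\LCS(\omega h,\omega)\ge(1-\eta)R\qquad\text{for every }h\in G.
\]
Given the chain, it can be written down in time polynomial in $R$.
\end{lemma}

\begin{proof}
Let $\omega^{(0)}$ be the one-letter word $1$. This settles the case $s=0$. Otherwise put $L=\lceil s/\eta\rceil$. We build words $\omega^{(j)}$ over $G_j$, of length $|G_j|L^j$, with $\LCS(\omega^{(j)}h,\omega^{(j)})\ge(1-j/L)|\omega^{(j)}|$ for all $h\in G_j$.

Write $\nu=\omega^{(j-1)}$. Let the coset of $a$ generate $G_j/G_{j-1}$, and let $c$ be the order of this quotient. Set
\[
\omega^{(j)}=(\nu a^0)(\nu a^1)\cdots(\nu a^{cL-1}).
\]
Given $h\in G_j$, choose $0\le f<c$ with $h\in G_{j-1}a^f$. By normality, $h_i=a^iha^{-i-f}$ lies in $G_{j-1}$. Block $i$ of $\omega^{(j)}h$ is $(\nu h_i)a^{i+f}$, and block $i+f$ of $\omega^{(j)}$ is $\nu a^{i+f}$. By induction these two blocks have a common subsequence of length at least $(1-(j-1)/L)|\nu|$. This pairing covers all but $f<c$ of the $cL$ blocks. The matched fraction is thus at least $(1-1/L)(1-(j-1)/L)\ge1-j/L$. Take $\omega=\omega^{(s)}$.
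\end{proof}

\begin{definition}[Periodic indexing]
Let $\omega=\omega_1\cdots\omega_R$ be the word of Lemma~\ref{lem:word} for $G$, and let $T$ be an ordered set. For an array $U=(U_{g,t})_{g\in G,t\in T}$ of indexed strings, put
\[
\Per(U)=\prod_{\rho=1}^R\ \prod_{t\in T}\ t\circ U_{\omega_\rho,t}.
\]
The factor belonging to one $\rho$ is a \emph{period}, and the factor belonging to one pair $(\rho,t)$ is a \emph{block}.
\end{definition}

The new index records $t$ but not $\rho$.

\begin{lemma}\label{lem:periodic}
Let $G$ be abelian, let $K=|T|\ge2$, and let $U,U'$ be arrays of indexed strings of length $N$. Let $\Lambda\ge0$.
\begin{enumerate}
\item[(a)] If some $h\in G$ satisfies $\sum_tD_W(U_{g,t},U'_{g+h,t})\le\Lambda$ for all $g$, then
\[
D_W(\Per(U),\Per(U'))\le R\Lambda+2RKN/\kappa^2.
\]
\item[(b)] If $\sum_tD(U_{g,t},U'_{g',t})\ge\Lambda$ for all $g,g'$, then
\[
D(\Per(U),\Per(U'))\ge R\Lambda\Bigl(1-\frac{2\Lambda}{KN}\Bigr).
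\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{lem:word} gives a monotone matching of at least $(1-\eta)R$ pairs of periods $(\rho,\rho')$ with $\omega_{\rho'}=\omega_\rho+h$. Each such pair can be matched block by block at cost at most $\Lambda$. At most $\eta R$ periods of each string remain, and they cost at most $2\eta RKNW=2RKN/\kappa^2$ in total.

(b) Fix a longest common subsequence. It leaves the same number $X=D(\Per(U),\Per(U'))$ of symbols unmatched in each string. Because of the index, it only matches symbols from blocks with the same $t$. Call a period of $\Per(U)$ \emph{split} if its matched symbols have partners in two or more periods of $\Per(U')$.

A period $\rho$ that is not split has all its partners in one period $\rho'$. It then has at least $\sum_tD(U_{\omega_\rho,t},U'_{\omega_{\rho'},t})\ge\Lambda$ unmatched symbols.

Now identify $T$ with $\{1,\dots,K\}$. A split period contains two consecutive matched symbols, in blocks $t\le t'$, whose partners lie in blocks $(\rho',t)$ and $(\rho'',t')$ with $\rho'<\rho''$. Between these two blocks of $\Per(U')$ there are at least $(K-t)+(t'-1)\ge K-1$ whole blocks, all unmatched. Different split periods give disjoint stretches of $\Per(U')$. So at most $X/((K-1)N)$ periods are split.

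It follows that $X\ge\Lambda\bigl(R-\frac{X}{(K-1)N}\bigr)$, and therefore
\[
X\ge\frac{R\Lambda}{1+\Lambda/((K-1)N)}\ge R\Lambda\Bigl(1-\frac{2\Lambda}{KN}\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:blackbox}]
Let $Z',S'$ be the embedding of $\mathcal P'$. Define
\[
Z(x)=\Per\bigl((Z'(x_{g,t}))_{g,t}\bigr),\qquad S(y)=\Per\bigl((S'(y_{g,t}))_{g,t}\bigr).
\]
The length is $RKN$, so the new unit is $r=RKN/\kappa$.

If $x$ satisfies $y$, property (i) lets us apply Lemma~\ref{lem:periodic}(a) with $\Lambda=(1+\sigma)KN/\kappa$. This gives $D_W(Z(x),S(y))\le(1+\sigma+2/\kappa)r$.

If $y$ conflicts with $y'$, property (ii) lets us apply Lemma~\ref{lem:periodic}(b) with $\Lambda=4(1-\lambda)(1-\sigma)KN/\kappa$. This gives
\[
D(S(y),S(y'))\ge4(1-\lambda)(1-\sigma)(1-8/\kappa)\,r\ge4(1-\sigma-\lambda-8/\kappa)\,r.\qedhere
\]
\end{proof}

\section{Embedding Linear Equations}\label{sec:embed}

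Fix a number $k$ of \emph{slots}. For a prime $p$ and an integer $M\ge1$, the system $\Lin(p,M)$ is defined as follows.
\begin{itemize}
\item An assignment holds a pair $(u_j,a_j)\in\F_p^M\times\F_p$ in each slot $j\in[k]$.
\item A query holds a pair $(v_j,b_j)\in\F_p^M\times\F_p$ in each slot $j\in[k]$.
\item The assignment satisfies the query if $\langle u_j,v_j\rangle+a_j=b_j$ for all $j$.
\item Two queries conflict if $v_j=v'_j$ and $b_j\ne b'_j$ for some $j$.
\end{itemize}

\begin{theorem}\label{thm:embed}
Fix $k$ and $0<\eps<1$. For every $d\ge2$ one can find a prime $p\ge5$, an integer $\kappa$ with $64/\eps\le\kappa=O(d)$, and an index set of size $d^{O(d)}$ such that the following holds for every integer $W\ge1$. The system $\Lin(p,2^d)$ has an embedding over this index set with error $\eps$ and length $(dW)^{O(d)}$. Each string $S(y)$ is computable in time $(dW)^{O(d)}$.
\end{theorem}

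We give two steps that shrink the system, and then embed a tiny system directly.

\subsection{Halving the Dimension}

\begin{lemma}\label{lem:fold}
For an odd prime $p$, there is an $(\F_p^{2k},\F_p^*)$-step with loss $2/(p-1)$ from $\Lin(p,2M)$ to $\Lin(p,M)$.
\end{lemma}

\begin{proof}
All slots use the same $t\in\F_p^*$, and each slot has its own copy of $\F_p^2$ in the group. We describe one slot and omit its subscript. For $g=(g_1,g_2)\in\F_p^2$ write $g(t)=g_1t+g_2t^{-1}$. Split vectors into halves, $u=(u^L,u^R)$ and $v=(v^L,v^R)$, and define
\[
(u,a)_{g,t}=\bigl(u^L+tu^R,\ a+g(t)\bigr),\qquad
(v,b)_{g,t}=\bigl(v^L+t^{-1}v^R,\ b+g(t)\bigr).
\]
For (i), suppose $\langle u,v\rangle+a=b$ and take $h=(\langle u^R,v^L\rangle,\langle u^L,v^R\rangle)$. Then
\[
\langle u^L+tu^R,\ v^L+t^{-1}v^R\rangle+a+g(t)=\langle u,v\rangle+h(t)+a+g(t)=b+(g+h)(t),
\]
as required.

For (ii), consider a slot in which the two queries hold $(v,b)$ and $(v,b')$ with $b\ne b'$. For every $t$ their new vectors are equal. Their new right sides are equal only if
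\[
(g_1-g'_1)t^2+(b-b')t+(g_2-g'_2)=0.
\]
This polynomial in $t$ is nonzero, so it has at most two roots.
\end{proof}

\subsection{Shrinking the Field}

\begin{lemma}\label{lem:field}
Let $p$ be prime, let $d'=\lceil\log p\rceil$, and let $p'>d'$ be prime. There is a $(\{0\},\F_{p'})$-step with loss $d'/p'$ from $\Lin(p,1)$ to $\Lin(p',2^{d'})$.
\end{lemma}

\begin{proof}
Identify $\F_p$ with $\{0,\dots,p-1\}$. For $b\in\F_p$, let $P_b$ be the polynomial over $\F_{p'}$ whose coefficients are the $d'$ binary digits of $b$. Number the coordinates of $\F_{p'}^{2^{d'}}$ from $0$, and let $\mathbf 1_v$ be the unit vector in coordinate $v$.

Given $t\in\F_{p'}$, treat each slot as follows. The pair $(u,a)$ of an assignment becomes $(u',0)$, where $u'[v]=P_{uv+a}(t)$ for $v\in\F_p$ and the other coordinates of $u'$ are zero. The pair $(v,b)$ of a query becomes $(\mathbf 1_v,P_b(t))$.

If $uv+a=b$, then $\langle u',\mathbf 1_v\rangle=P_b(t)$, which is (i). If $b\ne b'$, then $P_b$ and $P_{b'}$ are distinct polynomials of degree below $d'$. They agree at fewer than $d'$ points, which is (ii).
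\end{proof}

\subsection{The Base Case}

The constant $4$ originates here, as a distance in a bipartite graph.

\begin{lemma}\label{lem:base}
Let $p'$ be prime, let $s=2p'^{\,4k}$, and suppose $\kappa\ge s$. Then $\Lin(p',1)$ has an embedding with $\kappa$ indices, error $8/\kappa$, and length at most $\kappa\,(2\lceil s/\eta\rceil)^s$.
\end{lemma}

\begin{proof}
Form a graph whose vertices are the assignments, the queries, and a root $o$. Join each assignment to $o$ and to every query that it satisfies. The graph has at most $s$ edges. It is connected, since every query is satisfied by the assignment with $u_j=0$ and $a_j=b_j$. It is bipartite, with the assignments on one side. Conflicting queries are distinct, lie on the same side, and have no common neighbor. So every path between them has at least $4$ edges.

Regard sets of edges as vectors in $\F_2^\kappa$, with the unused coordinates equal to zero. Let $G$ be the group of edge sets in which all degrees are even. It is a product of at most $s$ copies of $\F_2$. For each vertex $w\ne o$, fix a path $f_w$ from $o$ to $w$. Take $T=[\kappa]$, and let $U^w_{g,t}$ be the one-symbol string whose index is trivial and whose bit is $(f_w+g)_t$. Set $Z(x)=\Per(U^x)$ and $S(y)=\Per(U^y)$. These strings have length $R\kappa$, so $r=R$.

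If $x$ satisfies $y$, then $h=f_x+f_y+\mathbf 1_{xy}$ lies in $G$, where $\mathbf 1_{xy}$ is the edge $xy$. For every $g$, the vectors $f_x+g$ and $f_y+g+h$ differ in exactly one coordinate. Lemma~\ref{lem:periodic}(a) with $N=1$, $K=\kappa$, and $\Lambda=1$ gives $D_W(Z(x),S(y))\le(1+2/\kappa)r$.

If $y$ conflicts with $y'$, then for all $g,g'\in G$ the edge set $(f_y+g)+(f_{y'}+g')$ has odd degree exactly at $y$ and $y'$. It therefore contains a path from $y$ to $y'$, and has at least $4$ edges. Lemma~\ref{lem:periodic}(b) with $\Lambda=4$ gives $D(S(y),S(y'))\ge4(1-8/\kappa)r$.
\end{proof}

\subsection{Composing the Steps (Theorem~\ref{thm:embed})}

\begin{proof}[\bf Proof of Theorem~\ref{thm:embed}]
Let $p$ be the least prime with $p-1\ge8d/\eps$, and put $d'=\lceil\log p\rceil$. Let $p'$ be the least prime with $p'-1\ge12d'/\eps$. Then $p=O(d)$ and $d',p'=O(\log d)$. Put
\[
\kappa=\max\bigl\{2p'^{\,4k},\ \lceil16(d+d'+2)/\eps\rceil\bigr\}=O(d).
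\]
Lemmas~\ref{lem:fold} and~\ref{lem:field} give a chain of steps
\[
\Lin(p,2^d)\xrightarrow{\ d\text{ steps}\ }\Lin(p,1)\xrightarrow{\ 1\text{ step}\ }\Lin(p',2^{d'})\xrightarrow{\ d'\text{ steps}\ }\Lin(p',1).
\]
Embed the last system by Lemma~\ref{lem:base}, and apply Theorem~\ref{thm:blackbox} once for each step, from right to left. The total error is at most
\[
\frac{2d}{p-1}+\frac{d'}{p'}+\frac{2d'}{p'-1}+\frac{8(d+d'+2)}{\kappa}\le\frac\eps4+\frac\eps4+\frac\eps2=\eps.
\]

The index set has size $\kappa\,(p'-1)^{d'}p'(p-1)^d=d^{O(d)}$ and does not depend on $W$. We have $1/\eta=O(d^2W)$. In the base case $s=(\log d)^{O(1)}=O(d)$, so the base length is $(dW)^{O(d)}$. Each of the $O(d)$ steps has a group with at most $2k$ cyclic factors, each of order $O(d)$. Each step therefore multiplies the length by $(dW)^{O(1)}$, and the final length is $(dW)^{O(d)}$. All the maps are explicit and operate on vectors of dimension $2^{O(d)}$, so evaluating the recursion takes time $(dW)^{O(d)}$.
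\end{proof}

\section{Hardness of Consensus (Theorem~\ref{thm:main})}\label{sec:hardness}

Let $0<\eps<1/12$. We prove the theorem with the bounds $(1+2\eps)\Delta$ and $4(1-3\eps)\Delta$. Replacing $\eps$ by $\eps/12$ then gives the stated form.

\subsection{The Strings}

Let $(V,E)$ be the graph given by Theorem~\ref{thm:coloring}, and let $\tau$ be as in Theorem~\ref{thm:raz}. Write each edge as an ordered pair $e=(e^1,e^2)$. Compute greedily a proper coloring $\pi\colon V\to[6]$. Its only purpose is to give each vertex a fixed slot.

Apply Theorem~\ref{thm:embed} with $k=6\tau$ and $d=\lceil\log|V|\rceil=O(\log n)$. Add the marker's index to the index set, and let $W=O(d\log d)$ be the number that Lemma~\ref{lem:binary} gives for this set. We obtain an embedding $Z,S$ of $\Lin(p,2^d)$ with error $\eps$, length $N=n^{O(\log\log n)}$, and unit $r=N/\kappa$. We name the slots by pairs in $[\tau]\times[6]$, identify the vertices with distinct coordinates of $\F_p^{2^d}$, and regard the colors $1,2,3$ as elements of $\F_p$.

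Let $G=S_3^\tau$, where $S_3$ is the group of permutations of the colors and $(gh)_i=g_i\circ h_i$. For $\be\in E^\tau$, an element $g\in G$ specifies an answer of the first prover: it gives the color $g_i(c)$ to the endpoint $e_i^c$, for $c=1,2$. We record this answer as a query $y(\be,g)$. Its slot $(i,\pi(e_i^c))$ holds
\[
\bigl(\mathbf 1_{e_i^c},\ g_i(c)\bigr)\qquad(i\in[\tau],\ c\in\{1,2\}),
\]
and every other slot holds $(0,0)$. The following fact is immediate.

\begin{claim}\label{clm:conflict}
Suppose that $w_i$ is an endpoint of both $e_i$ and $e'_i$ for every $i$. If the answers $(\be,g)$ and $(\be',g')$ color $\bw$ differently, then $y(\be,g)$ conflicts with $y(\be',g')$.
\end{claim}

\begin{proof}
If they differ on $w_i$, then in slot $(i,\pi(w_i))$ both queries hold the vector $\mathbf 1_{w_i}$, with different right sides.
\end{proof}

The group $G$ has a chain of length $2\tau$ with cyclic quotients. Let $\omega=\omega_1\cdots\omega_R$ be its word from Lemma~\ref{lem:word}, with $\eta=1/(\kappa^2W)$. Then $R=(\log n)^{O(1)}$. The list $\mathcal S$ has one string for each $\be\in E^\tau$, namely
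\[
s_{\be}=\Enc\Bigl(\#^N\prod_{\rho=1}^R\bigl(S(y(\be,\omega_\rho))\,\#^N\bigr)\Bigr).
\]
We set $\Delta=Rr$. There are polynomially many strings, and they can be computed in time $n^{O(\log\log n)}$.

\subsection{Satisfiable Formulas}

\begin{lemma}\label{lem:complete}
If the graph is $3$-colorable, then $\rad(\mathcal S)\le(1+2\eps)\Delta$.
\end{lemma}

\begin{proof}
Let $\chi$ be a proper $3$-coloring. For $g\in G$, let $x(g)$ be the assignment that holds $(u_i,0)$ in each of the six slots $(i,\cdot)$. Here $u_i[w]=g_i(\chi(w))$ for $w\in V$, and the other coordinates of $u_i$ are zero. Put
\[
z=\Enc\Bigl(\#^N\prod_{\rho=1}^R\bigl(Z(x(\omega_\rho))\,\#^N\bigr)\Bigr).
\]

Fix $\be$. As $\chi$ is proper, there is $h\in G$ with $h_i(c)=\chi(e_i^c)$ for all $i$ and $c=1,2$. Then $(gh)_i(c)=g_i(\chi(e_i^c))$, so $x(g)$ satisfies $y(\be,gh)$ for every $g\in G$.

By Lemma~\ref{lem:word} there is a monotone matching of at least $(1-\eta)R$ pairs $(\rho,\rho')$ with $\omega_{\rho'}=\omega_\rho h$. Match the initial runs of markers. For each pair, match the factor $\rho$ of $z$ with the factor $\rho'$ of $s_{\be}$, at $D_W$-cost at most $(1+\eps)r$. At most $\eta R$ factors remain on each side, and each has $2N$ symbols. By Lemma~\ref{lem:binary}(b),
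\[
\ED(z,s_{\be})\le(1+\eps)Rr+4\eta RNW=(1+\eps+4/\kappa)\Delta\le(1+2\eps)\Delta.\qedhere
\]
\end{proof}

\subsection{Unsatisfiable Formulas}

\begin{lemma}\label{lem:sound}
If the $\tau$-fold coloring game has value at most $\eps$, then $\SP(\mathcal S)\ge4(1-3\eps)\Delta$.
\end{lemma}

\begin{proof}
Fix an alignment of $\mathcal S$. Let $H(\be,\be')$ be the number of columns in which rows $\be$ and $\be'$ differ, and let $\bar H$ be its average over independent uniform $\be,\be'$. Positive values of $\mu$ are at least $1$, so it suffices to show $\bar H\ge4(1-3\eps)\Delta$. We may assume $\bar H\le4\Delta$. Then some row $\be_0$, which we call the reference, has $\E_{\be}H(\be_0,\be)\le4\Delta$.

We cut the alignment into strips, read a strategy for the game from each strip, and then compare correlated pairs of rows with independent pairs.

\medskip\noindent\emph{Cutting into strips.}
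The reference has $R+1$ runs of $N$ markers. Say that one of these markers is \emph{lost} for row $\be$ if row $\be$ differs from the reference somewhere in the span of that marker's codeword. The spans are disjoint, so at most $H(\be_0,\be)$ markers are lost. Hence there is $j\in[N]$ such that, on average over $\be$, at most $4\Delta/N=4R/\kappa$ of the $j$th markers of the runs are lost. Call these $R+1$ markers the \emph{posts}. For $\rho\in[R]$, \emph{strip} $\rho$ consists of the columns strictly between the spans of the $\rho$th and $(\rho+1)$st posts. The strips are disjoint.

Call row $\be$ \emph{regular} in a strip if its letters in that strip spell
\[
\Enc\bigl(\#^{i}\,S(y(\be,g))\,\#^{i'}\bigr)\qquad\text{for some $g\in G$ and $i,i'\ge0$.}
\]
The reference is regular in every strip.

Suppose that neither post bordering a strip is lost for row $\be$. By Lemma~\ref{lem:binary}(a), both posts are aligned with markers of $s_{\be}$. In the strip, row $\be$ therefore spells the encoding of some markers and a whole number of strings $S(y(\be,\cdot))$. If this number is one, the row is regular. Otherwise the row has either no symbols other than markers, or at least $2N$ of them, while the reference has exactly $N$. Lemma~\ref{lem:binary}(c), applied in the appropriate direction, then shows that the two rows differ in at least $N$ columns of the strip. This can happen in at most $H(\be_0,\be)/N$ strips.

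Let $\iota_\rho$ be the fraction of rows that are not regular in strip $\rho$. Each post borders at most two strips, so
\begin{equation}\label{eq:irregular}
\sum_{\rho=1}^R\iota_\rho\le2\cdot\frac{4R}{\kappa}+\frac{4\Delta}{N}=\frac{12R}{\kappa}.
\end{equation}

\medskip\noindent\emph{Reading a strategy.}
Draw $\bw$ as in the game. Then draw $\be$ and $\be'$ independently from the distribution of the first prover's question given $\bw$. Each of $\be$ and $\be'$ is uniform on $E^\tau$.

Fix a strip $\rho$. For each row $\be$ that is regular there, let $g(\be)$ be a group element witnessing this. For the other rows choose $g(\be)$ arbitrarily. The map $\be\mapsto g(\be)$ is a strategy for the first prover. Let $Q_{\bw}$ be the distribution, given $\bw$, of the colors that this strategy gives to $\bw$. The answers to $\be$ and $\be'$ color $\bw$ in the same way with probability
\[
\E_{\bw}\sum_{\alpha}Q_{\bw}(\alpha)^2\le\E_{\bw}\max_\alpha Q_{\bw}(\alpha)\le\eps.
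\]
The last inequality holds because the second prover could answer with the most likely $\alpha$.

So, with probability at least $1-\eps-2\iota_\rho$, both rows are regular in the strip and their answers color $\bw$ differently. In that event their queries conflict, by Claim~\ref{clm:conflict}. By Lemma~\ref{lem:binary}(c) and the definition of an embedding, the two rows then differ in at least $4(1-\eps)r$ columns of the strip. Summing over the strips and using~\eqref{eq:irregular} and $\kappa\ge64/\eps$,
\begin{equation}\label{eq:correlated}
\E_{\bw}\,\E_{\be,\be'\mid\bw}\,H(\be,\be')\ \ge\ 4(1-\eps)\Bigl(1-\eps-\frac{24}\kappa\Bigr)Rr\ \ge\ 4(1-3\eps)\Delta.
\end{equation}

\medskip\noindent\emph{Passing to independent rows.}
Fix a column. Let $q_{\bw}$ be the probability vector, on $\Sigma\cup\{\gap\}$, of the entry of row $\be$ in this column given $\bw$. The correlated rows differ in the column with probability $1-\E_{\bw}\|q_{\bw}\|_2^2$. Two independent uniform rows differ in it with probability $1-\|\E_{\bw}q_{\bw}\|_2^2$. By convexity, the second probability is at least the first. Summing over the columns shows that $\bar H$ is at least the left side of~\eqref{eq:correlated}.
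\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
A satisfiable formula gives a $3$-colorable graph, and Lemma~\ref{lem:complete} applies. An unsatisfiable formula gives a game of value at most $\eps$ by Theorem~\ref{thm:raz}, and Lemma~\ref{lem:sound} applies.
\end{proof}

\begin{remark}
For every $1\le\theta<\infty$, the objective $\min_z\bigl(\frac1m\sum_i\ED(z,s_i)^\theta\bigr)^{1/\theta}$ lies between $\med$ and $\rad$. Corollary~\ref{cor:main} therefore holds for it as well.
\end{remark}

\begin{remark}
The factor $\log\log n$ in the exponent comes from the $\Theta(\log n)$ halving steps. Each may add only $O(1/\log n)$ to the error, and each multiplies the length by a power of $\log n$. An embedding of polynomial length and constant error, with a comparable ratio $N/r$, would be the natural route to NP-hardness. We leave this open.
\end{remark}

\appendix
\section{The Factor Two}\label{app:two}

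The following facts are standard and essentially due to Gusfield~\cite{Gus}.

\begin{claim}
Inequality~\eqref{eq:chain} holds, and each of $\rad$, $\med$, and $\SP$ has a polynomial-time $2$-approximation.
\end{claim}

\begin{proof}
Given a string $z$, merge optimal alignments of $z$ with the strings $s_i$. Use one column for each letter of $z$, and a private column for each letter of $s_i$ that is aligned with a gap. By the triangle inequality in each column, rows $i$ and $j$ cost at most $\ED(z,s_i)+\ED(z,s_j)$. The resulting alignment of $\mathcal S$ thus has average cost at most $\frac2m\sum_i\ED(z,s_i)$. This proves $\SP\le2\med$, and $\med\le\rad$ is clear.

Every alignment has average cost at least $\frac1{m^2}\sum_{i,j}\ED(s_i,s_j)$. So the input string $s^*$ with the least average distance to the inputs has average distance at most $\SP\le2\med$. Merging alignments around $s^*$ gives average cost at most $2\SP$. Finally, any input string is within $2\rad$ of all the others, by the triangle inequality.
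\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} S.~Aaronson and A.~Wigderson. Algebrization: A new barrier in complexity theory. \emph{ACM Transactions on Computation Theory}, 1(1), 2009.

\bibitem{AKO} A.~Andoni, R.~Krauthgamer, and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. In \emph{FOCS}, 2010.

\bibitem{BLP} V.~Bafna, E.~L. Lawler, and P.~A. Pevzner. Approximation algorithms for multiple sequence alignment. \emph{Theoretical Computer Science}, 182, 1997.

\bibitem{BCK} A.~Bhangale, D.~Chakraborty, and R.~Kumar. Hardness of approximation of (multi-)LCS over small alphabet. In \emph{APPROX}, 2020. arXiv:2006.13449.

\bibitem{BDV} P.~Bonizzoni and G.~Della~Vedova. The complexity of multiple sequence alignment with SP-score that is a metric. \emph{Theoretical Computer Science}, 259, 2001.

\bibitem{BCCGP} J.~Bootle, A.~Cerulli, P.~Chaidos, J.~Groth, and C.~Petit. Efficient zero-knowledge arguments for arithmetic circuits in the discrete log setting. In \emph{EUROCRYPT}, 2016.

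\bibitem{CDK} D.~Chakraborty, D.~Das, and R.~Krauthgamer. Approximating the median under the Ulam metric. In \emph{SODA}, 2021.

\bibitem{CGLRR} L.~Chen, S.~Goldwasser, K.~Lyu, G.~N. Rothblum, and A.~Rubinstein. Fine-grained complexity meets IP = PSPACE. In \emph{SODA}, 2019.

\bibitem{CKL} V.~Cohen-Addad, Karthik C.~S., and E.~Lee. On approximability of clustering problems without candidate centers. In \emph{SODA}, 2021.

\bibitem{Eli} I.~Elias. Settling the intractability of multiple alignment. \emph{Journal of Computational Biology}, 13(7), 2006.

\bibitem{FHKS} U.~Feige, M.~M. Halld\'orsson, G.~Kortsarz, and A.~Srinivasan. Approximating the domatic number. \emph{SIAM Journal on Computing}, 32(1), 2002.

\bibitem{Gus} D.~Gusfield. Efficient methods for multiple sequence alignment with guaranteed error bounds. \emph{Bulletin of Mathematical Biology}, 55(1), 1993.

\bibitem{HS} B.~Haeupler and A.~Shahrasbi. Synchronization strings: Codes for insertions and deletions approaching the Singleton bound. In \emph{STOC}, 2017.

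\bibitem{HSS} B.~Haeupler, A.~Shahrasbi, and M.~Sudan. Synchronization strings: List decoding for insertions and deletions. In \emph{ICALP}, 2018.

\bibitem{HC} C.~de~la Higuera and F.~Casacuberta. Topology of strings: Median string is NP-complete. \emph{Theoretical Computer Science}, 230, 2000.

\bibitem{JKL} T.~Jiang, P.~Kearney, and M.~Li. Some open problems in computational molecular biology. \emph{Journal of Algorithms}, 34(1), 2000.

\bibitem{Just} W.~Just. Computational complexity of multiple sequence alignment with SP-score. \emph{Journal of Computational Biology}, 8(6), 2001.

\bibitem{KN} S.~Khot and A.~Naor. Nonembeddability theorems via Fourier analysis. \emph{Mathematische Annalen}, 334, 2006.

\bibitem{LMW00} M.~Li, B.~Ma, and L.~Wang. Near optimal multiple alignment within a band in polynomial time. In \emph{STOC}, 2000.

\bibitem{LMW02} M.~Li, B.~Ma, and L.~Wang. On the closest string and substring problems. \emph{Journal of the ACM}, 49(2), 2002.

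\bibitem{LFKN} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{Journal of the ACM}, 39(4), 1992.

\bibitem{Man} B.~Manthey. Non-approximability of weighted multiple sequence alignment. \emph{Theoretical Computer Science}, 296, 2003.

\bibitem{NR} F.~Nicolas and E.~Rivals. Hardness results for the center and median string problems under the weighted and unweighted edit distances. \emph{Journal of Discrete Algorithms}, 3, 2005.

\bibitem{Pet} E.~Petrank. The hardness of approximation: Gap location. \emph{Computational Complexity}, 4, 1994.

\bibitem{Pev} P.~A. Pevzner. Multiple alignment, communication cost, and graph matching. \emph{SIAM Journal on Applied Mathematics}, 52(6), 1992.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM Journal on Computing}, 27(3), 1998.

\bibitem{WJ} L.~Wang and T.~Jiang. On the complexity of multiple sequence alignment. \emph{Journal of Computational Biology}, 1(4), 1994.

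\end{thebibliography}

\end{document}
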